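\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\P{{\mathbf P}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cV{\mathcal{V}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fd{\mathfrak{d}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Normal Macaulayfication preserving the Cohen--Macaulay locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

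\begin{abstract}
We show that every algebraic variety in characteristic zero has a projective birational modification that is normal and Cohen--Macaulay, and that is an isomorphism wherever the variety already has these two properties. In particular, every normal Cohen--Macaulay variety has a normal Cohen--Macaulay compactification. We also show that a one-parameter family of normal Cohen--Macaulay projective varieties has, after a finite base change, a limit that is reduced and Cohen--Macaulay.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Macaulayfication} of a variety $X$ is a proper birational morphism $X'\to X$ with $X'$ Cohen--Macaulay. The first general constructions are due to Faltings \cite{Faltings}, and existence was proved by Kawasaki \cite{Kawasaki}. For compactifications and for models of families one needs more, namely that the morphism be an isomorphism over the Cohen--Macaulay locus of $X$. This was achieved by \v{C}esnavi\v{c}ius \cite[Theorem~1.6]{Ces}. His theorem does not provide a normal $X'$, even when $X$ is normal, and normalizing can destroy the Cohen--Macaulay property. Normal Macaulayfications were constructed by Brodmann \cite{Brodmann} when $X$ is normal and Cohen--Macaulay outside a subset of dimension at most one, and recently by MacBrough \cite{MacBrough} for all varieties over infinite fields. In characteristic zero, a resolution of singularities is a normal Macaulayfication, but it changes every singular point.

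The aim of this paper is to obtain normality while preserving the Cohen--Macaulay locus, in characteristic zero. As far as we know, this does not follow from the constructions above, and was open even for threefolds. We work over an algebraically closed field $k$ of characteristic zero (for other fields of characteristic zero, see Remark~\ref{rmk_field}). A variety is an integral separated scheme of finite type over $k$.

\smallskip

\noindent
{\bf Modifications and compactifications.}
Our main result is the following.

\begin{thm}\label{thm_main}
Let $X$ be a variety, and let $U\subseteq X$ be a nonempty open subset that is normal and Cohen--Macaulay. There is a projective birational morphism
$$\pi\colon X'\to X$$
such that $X'$ is normal and Cohen--Macaulay and $\pi$ is an isomorphism over $U$. If $X$ is normal, then $\pi$ can be taken to be the blow-up of a closed subscheme disjoint from $U$.
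\end{thm}

This gives a normal version, for varieties in characteristic zero, of the compactification result in \cite[Corollary~1.11]{Ces}.

\begin{cor}\label{cor_compact}
Every normal Cohen--Macaulay variety $U$ is the complement of an effective Cartier divisor in a complete normal Cohen--Macaulay variety. If $U$ is quasi-projective, then the latter can be taken to be projective.
\end{cor}

If the singular locus of $U$ is closed in $X$, then Theorem~\ref{thm_main} follows by resolving the singularities of its complement. The difficulty comes from singular points of $U$ that specialize to points where $X$ is not Cohen--Macaulay. This already happens in dimension three.

\begin{eg}
Let $C$ be a smooth projective curve of genus $g\geq 2$, and let $0\in T$ be a point on a smooth affine curve. Consider a line bundle $\cL$ on $C\times T$, of degree $2g-2$ on the fibers over $T$, such that $\cL_t\simeq\omega_C$ if and only if $t=0$. The threefold
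$$X=\Spec\bigoplus_{m\geq 0}H^0(C\times T,\cL^{m})$$
is normal. Its fibers over $t\neq 0$ are normal cones over $C$, so $X$ is Cohen--Macaulay there and singular along the curve of vertices. The coordinate ring of the fiber over $0$ has colength one in the canonical ring of $C$, so $X$ is not Cohen--Macaulay at the vertex over $0$. Theorem~\ref{thm_main} gives a normal Cohen--Macaulay blow-up whose center is supported at this single point.
\end{eg}

\noindent
{\bf Divisorial sheaves and degenerations.}
We deduce Theorem~\ref{thm_main} from a more precise statement for projective varieties.

\begin{thm}\label{thm_proj}
Let $X$ be a normal projective variety, and let $D$ be an effective Cartier divisor such that $X\smallsetminus D$ is Cohen--Macaulay. There is a blow-up $\pi\colon X'\to X$ of a closed subscheme supported on $D$ such that $X'$ is normal and the sheaves
$$\cO_{X'}\big(\lfloor c\,\pi^*D\rfloor\big),\qquad c\in\Q,$$
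are all Cohen--Macaulay. In particular, $X'$ is Cohen--Macaulay.
\end{thm}

The sheaves with $c\neq 0$ describe the normalized cyclic covers branched along $\pi^*D$, and this leads to an application to families. A one-parameter family of reduced projective schemes has a reduced limit after a finite base change; see for instance \cite{AK}. A family of Cohen--Macaulay projective schemes has a Cohen--Macaulay limit by \cite[Corollary~1.8]{Ces}. When the generic fiber is normal, one limit can have both properties.

\begin{cor}\label{cor_limit}
Let $R$ be the local ring of a smooth curve at a closed point, with uniformizer $t$ and fraction field $K$. Let $V$ be an integral projective $K$-scheme that is normal and Cohen--Macaulay. There are an integer $e\geq 1$ and a normal scheme $\cV$, flat and projective over $R[t^{1/e}]$, whose generic fiber is $V\otimes_KK(t^{1/e})$ and whose special fiber is reduced and Cohen--Macaulay.
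\end{cor}

\noindent
{\bf The method.}
We do not use the existing Macaulayfication theorems. We fiber $X$ in curves over a projective space $P$, by projecting from a point as in \cite{BP}. Locally on $P$, an equation $x$ of $D$ then presents a neighborhood of $D$ as a finite cover of $P\times\A^1$. We show that the normalization of this cover becomes flat after a blow-up of $P\times\A^1$ whose center is supported on $\{x=0\}$ and is invariant under rescaling $x$. Invariance makes the pullback of the center independent of the choice of $x$, so the local constructions glue.

The use of a discriminant together with Abhyankar's lemma goes back to Jung; see \cite[Section~2.3]{Kollar}. We cannot resolve the discriminant, since this would modify $X\smallsetminus D$. We only arrange that its strict transform contain no orbit of the rescaling action, and then regard the cover as a family of covers of these orbits. The statement we need about such families, Lemma~\ref{lem_curves}, is a tame variant for curves of the reduced fiber theorem of Bosch, L\"utkebohmert and Raynaud \cite{BLR}. Its flattening step is related to Koll\'ar's husks \cite{Husks}.

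Characteristic zero is essential to the argument, through resolution of singularities and tameness of ramification. We obtain no result in positive characteristic, and the modifications we construct depend on choices.

\smallskip

\noindent
{\bf Outline.}
Section~\ref{sec_review} collects the facts we need about blow-ups and normalizations. Section~\ref{sec_local} treats finite covers of $P\times\A^1$. The results stated above are proved in Section~\ref{sec_global}.

\section{Review of admissible blow-ups, normalizations, and Kummer covers}\label{sec_review}

\subsection{Conventions and notation}
We write $k(T)$ for the function field of a variety $T$, and $G$ for the multiplicative group, with coordinate $s$. Ideals are coherent sheaves of ideals. Given $T'\to T$, we say that an ideal $\fa$ on $T$ is invertible on $T'$ if $\fa\cO_{T'}$ is invertible. A product of nonzero ideals on a variety is invertible if and only if each factor is. We abbreviate ``simple normal crossing'' to ``snc'', and we allow snc divisors to be empty.

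\subsection{Admissible blow-ups}
Let $U$ be a dense open subset of a variety $T$. An ideal on $T$ is \emph{$U$-admissible} if it restricts to the unit ideal on $U$. A \emph{$U$-admissible blow-up} is the blow-up of such an ideal; we identify $U$ with its inverse image. When $T$ comes with a nonzero regular function $x$, we call $\{x=0\}$ the \emph{boundary}, we write $T^\circ$ for its complement, and ``admissible'' means ``$T^\circ$-admissible''.

\begin{lem}\label{lem_blowup}
Let $T$ be a normal variety and $U$ a dense open subset.
\begin{enumerate}
\item[i)] If $T_0\subseteq T$ is open and nonempty, then every $(U\cap T_0)$-admissible ideal on $T_0$ extends to a $U$-admissible ideal on $T$.
\item[ii)] A composition $T_2\to T_1\to T$ of $U$-admissible blow-ups is a $U$-admissible blow-up.
\item[iii)] The normalization of a $U$-admissible blow-up of $T$ is a $U$-admissible blow-up of $T$.
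\end{enumerate}
If $G$ acts on $T$ and the given open subsets and ideals are invariant, then the ideals obtained in {\rm i)} and {\rm ii)} can be taken invariant.
\end{lem}

\begin{proof}
For i), take the scheme-theoretic closure of the corresponding subscheme. For ii), write $\tau\colon T_1=\Bl_{\fa}T\to T$ and $T_2=\Bl_{\fc}T_1$. Since $\tau_*\cO_{T_1}=\cO_T$, the sheaf $\fc'=\tau_*(\fa^n\fc)$ is a $U$-admissible ideal. For $n\gg0$ we have $\fc'\cO_{T_1}=\fa^n\fc$, hence $T_2=\Bl_{\fa\fc'}T$. Both constructions preserve invariance. For iii), the normalization of $\Bl_{\fa}T$ is the blow-up of the integral closure of $\fa^n$, for $n$ sufficiently divisible.
\end{proof}

We will use the flattening theorem of Raynaud and Gruson \cite[Premi\`ere partie, Th\'eor\`eme~5.2.2]{RG} in the following form. Let $Z\to T$ be a morphism of varieties and let $\cQ$ be a coherent sheaf on $Z$ that is flat over $U$. Then there is a $U$-admissible blow-up $T_1\to T$ such that the strict transform of $\cQ$ is flat over $T_1$. The strict transform is the pullback of $\cQ$ to $Z\times_TT_1$, modulo the sections supported over the exceptional divisor.

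\subsection{Smooth models}\label{sec_models}
Let $P$ be a smooth variety and put $Y=P\times\A^1$, with $x$ the coordinate on $\A^1$. The group $G$ acts on $Y$ by $s\cdot(y,x)=(y,sx)$. The invariant admissible ideals on $Y$ are those of the form
\begin{equation}\label{eq_invariant}
\fb=\sum_{j=0}^N x^j\fb_j\cO_Y,\qquad\text{where }\fb_j\subseteq\cO_P\text{ and }\fb_N=\cO_P.
\end{equation}
A \emph{smooth model} of $Y$ is a blow-up $Y'\to Y$ of such an ideal, such that $Y'$ is smooth and its boundary is an snc divisor. The action of $G$ lifts to $Y'$.

Every invariant admissible ideal $\fa$ is invertible on some smooth model. Indeed, apply functorial principalization \cite[Theorem~3.35]{Kollar} to $x\fa$. It gives a sequence of blow-ups with smooth centers lying over $\{x=0\}$, after which $x\fa$ defines a divisor with snc support. The centers are invariant by functoriality, so the composition is a smooth model by Lemma~\ref{lem_blowup}.

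\subsection{Normalizations}
Let $T$ be a normal variety with a nonzero regular function $x$, and let $L$ be a finite \'etale $k(T)$-algebra. Let $\rho\colon Z\to T$ be the normalization of $T$ in $L$. For $c\in\Q$ we put
$$\cN_c(T,L)=\rho_*\cO_Z\big(\lfloor c\cdot\dv_Z(x)\rfloor\big).$$
If $c=a/b$ with $b>0$, then its local sections are the $\ell\in L$ such that $\ell^bx^a$ is integral over $\cO_T$. These sheaves are coherent and reflexive, and their formation commutes with \'etale base change. For a dominant morphism $T'\to T$ of normal varieties, we keep the notation $x$ and $L$ for the pullback of $x$ and for $L\otimes_{k(T)}k(T')$.

We say that $(T,L)$ is \emph{good} if $\cN_c(T,L)$ is locally free for every $c\in\Q$. This can be checked on an \'etale cover of $T$. If $T$ is smooth and $(T,L)$ is good, then all the sheaves $\cO_Z(\lfloor c\cdot\dv_Z(x)\rfloor)$ are Cohen--Macaulay, since $\rho$ is finite.

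\subsection{Kummer covers}
The next lemma allows us to check goodness on ramified abelian covers.

\begin{lem}\label{lem_descent}
Suppose that $T$ is smooth. Let $q\colon W\to T$ be its normalization in a finite abelian extension of $k(T)$ that contains an element $\xi$ with $\xi^b=x$. If $\cN_0(W,L)$ is locally free on $W$, then $\cN_{a/b}(T,L)$ is locally free on $T$ for every integer $a$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the Galois group. The eigensheaves of $\Gamma$ on $q_*\cO_W$ are reflexive of rank one, hence invertible. Thus $q$ is flat and $q_*\cN_0(W,L)$ is locally free. Let $\chi$ be the character by which $\Gamma$ acts on $\xi^a$. The $\chi$-eigenspace of $L\otimes_{k(T)}k(W)$ is $L\xi^a$, and $\ell\xi^a$ is integral over $\cO_T$ if and only if $\ell^bx^a$ is. Therefore $\cN_{a/b}(T,L)$ is isomorphic to the $\chi$-eigensheaf of $q_*\cN_0(W,L)$, which is a direct summand.
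\end{proof}

\begin{lem}\label{lem_abhyankar}
Suppose that $T$ is smooth, with snc boundary. Let $h$ be a nonzero regular function on $T$ such that the normalization of $T$ in $L$ is \'etale over $\{xh\neq0\}$, and put $e=(\dim_{k(T)}L)!$.
\begin{enumerate}
\item[i)] Assume that the components of the boundary have equations $z_1,\ldots,z_r\in\cO(T)$, and let $W$ be the normalization of $T$ in $k(T)(z_1^{1/e},\ldots,z_r^{1/e})$. Then $W$ is smooth, it is \'etale over $T^\circ$, and $\cN_0(W,L)$ is an \'etale $\cO_W$-algebra over $\{h\neq0\}$.
\item[ii)] The pair $(\{h\neq0\},L)$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
The variety $W$ is a connected component of the cover defined by $w_i^e=z_i$, for $1\leq i\leq r$. This cover is smooth by the snc condition, and it is \'etale over $T^\circ$. The ramification indices of $L$ along the boundary divide $e$. By Abhyankar's lemma, $\cN_0(W,L)$ is therefore \'etale at all codimension one points of $\{h\neq0\}$. Purity of the branch locus now gives i); see \cite[Expos\'e~X, 3.1 and 3.6]{SGA1} for these two results.

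For ii), we may work locally, and so assume that $h$ is a unit and that i) applies. Given $b>0$, let $W'$ be the normalization of $W$ in $k(W)(x^{1/b})$, an abelian extension of $k(T)$. The pullback of $\cN_0(W,L)$ to $W'$ is an \'etale algebra, hence normal. It thus equals $\cN_0(W',L)$, and Lemma~\ref{lem_descent} applies.
\end{proof}

\section{Proof of the flattening result for finite covers}\label{sec_local}

We first treat a family of covers of the curve $G$, under the assumption that the horizontal part of the branch locus contains no fiber.

\begin{lem}\label{lem_curves}
Let $\Sigma$ be a smooth variety with a nonzero regular function $x$ whose zero set is an snc divisor. Let $L$ be a finite \'etale $k(\Sigma\times G)$-algebra, and let $h\in\cO(\Sigma\times G)$ be a function that does not vanish identically on any fiber $\{\sigma\}\times G$. Suppose that the normalization of $\Sigma\times G$ in $L$ is flat over $\{x\neq0\}$ and \'etale over $\{xh\neq0\}$.

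Then there is an admissible ideal $\fc$ on $\Sigma$ with the following property. If $\Sigma'$ is a smooth variety, $\Sigma'\to\Sigma$ is an isomorphism over $\Sigma^\circ$, and $\fc$ is invertible on $\Sigma'$, then $(\Sigma'\times G,L)$ is good.
\end{lem}

\begin{proof}
It is enough to find such an ideal on each member of a finite open cover of $\Sigma$, since we can extend these ideals by Lemma~\ref{lem_blowup} and take their product. We thus assume that $\Sigma$ is affine and that the components of its boundary have equations $z_1,\ldots,z_r$. With $e$ as in Lemma~\ref{lem_abhyankar}, let $W$ be the normalization of $\Sigma$ in $k(\Sigma)(z_1^{1/e},\ldots,z_r^{1/e})$. Its Galois group $\Gamma$ is abelian and killed by $e$.

Put $\cA=\cN_0(W\times G,L)$. Over $\{h\neq0\}$ this is an \'etale algebra, by Lemma~\ref{lem_abhyankar} applied to $\Sigma\times G$. Over $\{x\neq0\}$ it is locally free, by the flatness hypothesis and \'etale base change. Hence $\cA$ is locally free outside
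$$B=\{x=h=0\}\subseteq W\times G.$$

We next construct $\fc$. Since $W\times G$ is affine, we can choose finitely many generators of $\cA^\vee$. They define a morphism $\cA\to\cO^{\oplus n}$, whose cokernel we denote by $\cQ$. Outside $B$ this morphism is the inclusion of a subbundle, so $\cQ$ is locally free there. In particular, $\cQ$ is flat over $W^\circ$. By the flattening theorem, there is an admissible ideal $\fd$ on $W$ such that the strict transform $\cQ_1$ of $\cQ$ is flat over $W_1=\Bl_{\fd}W$. Define $\cA_1$ by the exact sequence
\begin{equation}\label{eq_kernel}
0\longrightarrow\cA_1\longrightarrow\cO_{W_1\times G}^{\oplus n}\longrightarrow\cQ_1\longrightarrow0.
\end{equation}
As $\cQ_1$ is flat over $W_1$, so is $\cA_1$, and (\ref{eq_kernel}) remains exact on every fiber over $W_1$. The restriction of $\cA_1$ to such a fiber is then torsion-free on a smooth curve, hence locally free. By the fiberwise criterion for flatness, $\cA_1$ is locally free on $W_1\times G$. Outside the inverse image of $B$, the pullback of $\cQ$ is locally free and thus equal to $\cQ_1$. On this open set, $\cA_1$ is therefore the pullback of $\cA$.

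The ideal $\prod_{\gamma\in\Gamma}\gamma(\fd)$ is admissible and $\Gamma$-stable, so it is generated by eigenfunctions $g_1,\ldots,g_l$ of $\Gamma$. Each $g_i^e$ belongs to $\cO(\Sigma)$, and we define
$$\fc=(g_1^e,\ldots,g_l^e).$$
This is an admissible ideal on $\Sigma$.

Now let $\Sigma'$ be as in the statement, and fix $b>0$. Let $W'$ be the normalization of $\Sigma'$ in $k(W)(x^{1/b})$, which is an abelian extension of $k(\Sigma')=k(\Sigma)$. There is a natural morphism $W'\to W$, and it is \'etale over $W^\circ$. Locally on $W'$, one of the $g_i^e$ divides all the others. Since $W'$ is normal, the corresponding $g_i$ divides all the $g_j$. It follows that $\prod_\gamma\gamma(\fd)$ is invertible on $W'$, hence so is $\fd$, and $W'\to W$ factors through $W_1$.

Let $\cA'$ be the pullback of $\cA_1$ to $W'\times G$, and let $B'$ be the inverse image of $B$. Outside $B'$, the locally free sheaf $\cA'$ is the pullback of the algebra $\cA$. This pullback is normal outside $B'$: over $\{h\neq0\}$ it is \'etale over a normal variety, and over $\{x\neq0\}$ it is obtained from $\cA$ by \'etale base change. We conclude that
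\begin{equation}\label{eq_agree}
\cA'\simeq\cN_0(W'\times G,L)\quad\text{outside }B'.
\end{equation}
The set $B'$ lies over the boundary of $W'$, and it meets each fiber $\{w\}\times G$ in a finite set, by the hypothesis on $h$. It therefore has codimension at least two. Both sides of (\ref{eq_agree}) are reflexive, so they are isomorphic everywhere, and $\cN_0(W'\times G,L)$ is locally free. Lemma~\ref{lem_descent}, applied to $W'\times G\to\Sigma'\times G$, shows that $\cN_{a/b}(\Sigma'\times G,L)$ is locally free for all $a$. Since $b$ was arbitrary, this completes the proof.
\end{proof}

We now apply the lemma to families of $G$-orbits. We use the notation of Section~\ref{sec_models}.

\begin{prop}\label{prop_local}
Let $P$ be a smooth affine variety, let $Y=P\times\A^1$, and let $\rho\colon Z\to Y$ be a finite surjective morphism from a normal variety. Suppose that $\rho$ is flat over $\{x\neq0\}$ and \'etale over $\{x\Delta\neq0\}$, where
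$$\Delta=\sum_j\Delta_jx^j\in\cO(P)[x]$$
has at least one coefficient that is a unit. Then there is an invariant admissible ideal $\fa$ on $Y$ such that $(Y',k(Z))$ is good for every smooth model $Y'$ on which $\fa$ is invertible.
\end{prop}

\begin{proof}
Put $L=k(Z)$. The ideal $\fa_0$ generated by the individual terms $\Delta_jx^j$ is invariant and admissible. Choose a smooth model $Y_1$ on which it is invertible. For each $i$ with $\Delta_i\neq0$, let $V_i\subseteq Y_1$ be the open set where $\Delta_ix^i$ generates $\fa_0\cO_{Y_1}$. These sets are invariant and cover $Y_1$. On $V_i$ we have the regular functions
$$h_{ij}=\frac{\Delta_jx^j}{\Delta_ix^i}\qquad\text{and}\qquad h_i=\sum_jh_{ij},$$
which satisfy
\begin{equation}\label{eq_weights}
h_{ii}=1,\qquad h_{ij}(s\cdot p)=s^{j-i}h_{ij}(p),\qquad \Delta=\Delta_ix^i\cdot h_i.
\end{equation}
Since $\fa_0$ is admissible, $\Delta_ix^i$ is a unit on $V_i^\circ$. The normalization of $V_i$ in $L$ is therefore flat over $\{x\neq0\}$ and \'etale over $\{xh_i\neq0\}$.

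For $j\neq i$ with $\Delta_j\neq0$, consider the invariant open set $V_{ij}=\{h_{ij}\neq0\}\subseteq V_i$ and its closed subscheme $\Sigma=\{h_{ij}=1\}$. By (\ref{eq_weights}), the action morphism
$$\alpha\colon\Sigma\times G\to V_{ij},\qquad(\sigma,s)\mapsto s\cdot\sigma,$$
is the base change of $G\to G$, $s\mapsto s^{j-i}$, along $h_{ij}\colon V_{ij}\to G$. It is thus an \'etale torsor under the group $\mu$ of $|j-i|$-th roots of unity, which acts by $\zeta\cdot(\sigma,s)=(\zeta^{-1}\cdot\sigma,\zeta s)$. It is also $G$-equivariant, for the action of $G$ on the second factor. We have
$$\alpha^*x=s\cdot x|_\Sigma\qquad\text{and}\qquad\alpha^*h_i=\sum_l s^{l-i}\,h_{il}|_\Sigma.$$
Since $\alpha$ is \'etale, $\Sigma$ is smooth, and the first formula shows that the zero set of $x|_\Sigma$ is an snc divisor. The second formula is a Laurent polynomial in $s$ with constant term $1$, so $\alpha^*h_i$ does not vanish identically on any fiber $\{\sigma\}\times G$.

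Lemma~\ref{lem_curves} therefore applies to each connected component of $\Sigma$, with the pullback of $L$ and with $h=\alpha^*h_i$. Let $\fc$ be the resulting ideal on $\Sigma$. Its pullback to $\Sigma\times G$ is $G$-invariant. The product of the $\mu$-translates of this pullback descends along $\alpha$ to an invariant admissible ideal $\fc_{ij}$ on $V_{ij}$. Extend each $\fc_{ij}$ to an invariant admissible ideal on $Y_1$, and blow up the product of these extensions. By Lemma~\ref{lem_blowup}, the result is the blow-up of an invariant admissible ideal $\fa$ on $Y$.

Let $Y'$ be a smooth model on which $\fa$ is invertible. Then $Y'\to Y$ factors through a morphism $\tau\colon Y'\to Y_1$, and all the $\fc_{ij}$ are invertible on $Y'$. The morphism $\tau$ is the identity over $Y^\circ$, hence it is equivariant. We check that $(Y',L)$ is good near a given closed point $p$. Choose $i$ such that $\tau(p)\in V_i$.

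If $h_i(\tau(p))\neq0$, then we conclude by Lemma~\ref{lem_abhyankar} ii), applied to $\tau^{-1}(V_i)$. Suppose that $h_i(\tau(p))=0$. As $h_{ii}=1$, we have $\tau(p)\in V_{ij}$ for some $j\neq i$. With $\Sigma$ as above, put $\Sigma'=\tau^{-1}(\Sigma)$. The action morphism
$$\Sigma'\times G\to\tau^{-1}(V_{ij})$$
is the base change of $\alpha$, so it is \'etale and surjective. It follows that $\Sigma'$ is smooth and that none of its components lies in the boundary. Moreover, $\Sigma'\to\Sigma$ is an isomorphism over $\{x\neq0\}$. The pullback of $\fc$ to $\Sigma'\times G$ is a factor of the pullback of $\fc_{ij}$, hence $\fc$ is invertible on $\Sigma'$. By the choice of $\fc$, every component of $\Sigma'\times G$ is good for $L$. Thus $(\tau^{-1}(V_{ij}),L)$ is good as well.
\end{proof}

\section{Proof of the main results}\label{sec_global}

We begin with the projective case.

\begin{proof}[Proof of Theorem~\ref{thm_proj}]
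We may assume that $D\neq0$ and $d=\dim X\geq2$, since otherwise the identity has the required properties.

We first fiber $X$ in curves. Choose a finite surjective morphism $\psi\colon X\to\P^d$, and a closed point $o\notin\psi(D)$ over a neighborhood of which $\psi$ is \'etale. Put
$$\widetilde X=X\times_{\P^d}\Bl_o\P^d.$$
This is the blow-up of $X$ at finitely many smooth points outside $D$. We may thus view $D$ as a divisor on the normal projective variety $\widetilde X$, and $\widetilde X\smallsetminus D$ is Cohen--Macaulay. Projection from $o$ gives a morphism
$$\varphi\colon\widetilde X\to P=\P^{d-1}.$$
Let $F$ be its fiber over a closed point $y\in P$. Then $F$ is finite over a line through $o$. Every irreducible component of $F$ has dimension at least one, so it maps onto this line. By the choice of $o$, it follows that $F\cap D$ is finite and that $\varphi$ is smooth at the generic points of $F$.

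We next construct a finite cover of $P_0\times\A^1$, for an affine open neighborhood $P_0$ of $y$. Choose an ample line bundle $H$ on $\widetilde X$ such that both $H$ and $H(-D)$ are globally generated. A general section $u_0$ of $H(-D)$ does not vanish at any point of $F\cap D$, and has finitely many zeros on $F$. Let $u$ be its image in $H^0(\widetilde X,H)$, and choose $v\in H^0(\widetilde X,H)$ with no zero in common with $u$ on $F$. Since $\varphi$ is proper, we can choose $P_0$ so that, on $\varphi^{-1}(P_0)$, the sections $u$ and $v$ have no common zero and $u_0$ has no zero on $D$. The morphism
$$\big(\varphi,[u:v]\big)\colon\varphi^{-1}(P_0)\to P_0\times\P^1$$
is proper and pulls back $\cO_{\P^1}(1)$ to $H$. Hence it is finite, and it is surjective for dimension reasons. Let
$$\rho\colon Z\to P_0\times\A^1$$
be its restriction to $Z=\{v\neq0\}$, so that $\rho^*x=u/v$. The open set $Z$ contains $D\cap\varphi^{-1}(P_0)$, and
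\begin{equation}\label{eq_equation}
\dv_Z(x)=D\quad\text{in a neighborhood of }D\cap Z.
\end{equation}

Over $\{x\neq0\}$ the source of $\rho$ is Cohen--Macaulay and the target is smooth, so $\rho$ is flat there. The function $u/v$ is nonconstant on each component of $F$. As the characteristic is zero and $\varphi$ is smooth at the generic points of $F$, the morphism $\rho$ is \'etale at these points. Its branch locus therefore does not contain $\{y\}\times\A^1$, and there is $\Delta\in\cO(P_0)[x]$ that vanishes on the branch locus but not identically on this line. After shrinking $P_0$ around $y$, some coefficient of $\Delta$ is a unit. Thus Proposition~\ref{prop_local} applies to $\rho$.

We now glue. Cover $P$ by finitely many open sets $P_\lambda$ as above, with morphisms $\rho_\lambda\colon Z_\lambda\to P_\lambda\times\A^1$. Let $\fa_\lambda$ be the ideals given by Proposition~\ref{prop_local}. Extend them to invariant admissible ideals on $Y=P\times\A^1$, and choose a smooth model $Y'=\Bl_{\fb}Y$ on which their product is invertible. Write $\fb$ as in (\ref{eq_invariant}), and define
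$$\cI=\sum_{j=0}^N\big(\fb_j\cO_{\widetilde X}\big)\cdot\cO_{\widetilde X}(-jD),$$
where the $\fb_j$ are pulled back by $\varphi$. This ideal contains $\cO_{\widetilde X}(-ND)$, so it defines a subscheme supported on $D$. Since $\widetilde X\to X$ is an isomorphism near $D$, we may regard this as a subscheme of $X$. Let $\pi\colon X'\to X$ be its normalized blow-up. By Lemma~\ref{lem_blowup} iii), $\pi$ is itself the blow-up of a subscheme supported on $D$.

It remains to check that the sheaves $\cO_{X'}(\lfloor c\,\pi^*D\rfloor)$ are Cohen--Macaulay. This holds over $X\smallsetminus D$ by hypothesis, so it is enough to work over a neighborhood of $D\cap Z_\lambda$, for each $\lambda$. By (\ref{eq_equation}), on such a neighborhood we have
$$\cI=\fb\,\cO_{Z_\lambda},$$
where $\fb$ is pulled back by $\rho_\lambda$. Let $Y'_\lambda$ be the part of $Y'$ lying over $P_\lambda$. The blow-up of $\fb\,\cO_{Z_\lambda}$ is a closed subscheme of $Z_\lambda\times_YY'$, hence it is finite over $Y'_\lambda$. Its normalization $Z'_\lambda$ is therefore the normalization of $Y'_\lambda$ in $k(Z_\lambda)$. Over our neighborhood, $X'$ is identified with $Z'_\lambda$ and $\pi^*D$ with $\dv(x)$. Now $Y'_\lambda$ is a smooth model of $P_\lambda\times\A^1$ on which $\fa_\lambda$ is invertible, so $(Y'_\lambda,k(Z_\lambda))$ is good. The sheaves $\cO_{Z'_\lambda}(\lfloor c\cdot\dv(x)\rfloor)$ are thus Cohen--Macaulay, as required.
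\end{proof}

To pass to arbitrary varieties we use Noetherian induction, as in \cite{Ces}.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The normalization of $X$ is finite and is an isomorphism over $U$, so we may assume that $X$ is normal. We need to find a $U$-admissible blow-up that is normal and Cohen--Macaulay.

Suppose first that $X$ is quasi-projective. Embed it as an open subset of a normal projective variety $\overline X$. In the normalized blow-up of $\overline X\smallsetminus U$, the complement of $U$ is the support of an effective Cartier divisor. Theorem~\ref{thm_proj} and Lemma~\ref{lem_blowup} then give a normal Cohen--Macaulay $U$-admissible blow-up of $\overline X$, which we restrict over $X$.

In general, consider the closed subsets $S\subseteq X\smallsetminus U$ for which there is a $U$-admissible blow-up $\tau\colon X_1\to X$ such that $X_1$ is normal and $\tau^{-1}(X\smallsetminus S)$ is Cohen--Macaulay. The set $X\smallsetminus U$ is one of them. Choose a minimal such $S$, with a corresponding $\tau$, and suppose that $S\neq\emptyset$.

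Let $X_0\subseteq X$ be an affine open subset that meets $S$. The variety $\tau^{-1}(X_0)$ is normal and quasi-projective, and its open subset $\tau^{-1}(X_0\smallsetminus S)$ is nonempty and Cohen--Macaulay. By the previous case, there is a closed subscheme of $\tau^{-1}(X_0)$, supported over $S$, whose blow-up is normal and Cohen--Macaulay. Let $X_2$ be the normalized blow-up of its scheme-theoretic closure in $X_1$. By Lemma~\ref{lem_blowup}, $X_2\to X$ is a $U$-admissible blow-up. It is Cohen--Macaulay both over $X\smallsetminus S$ and over $X_0$. This contradicts the minimality of $S$, hence $S$ is empty.
\end{proof}

We finally deduce the two corollaries.

\begin{proof}[Proof of Corollary~\ref{cor_compact}]
By Nagata's theorem \cite{Nagata}, $U$ is an open subset of a complete variety $X$. If $U$ is quasi-projective, we take $X$ projective. After blowing up $X\smallsetminus U$, we may assume that this set is the support of an effective Cartier divisor. We then apply Theorem~\ref{thm_main} and pull back the divisor.
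\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_limit}]
Write $R=\cO_{C,0}$, with $C$ a smooth projective curve. Normalizing the closure of $V$ in some $\P^n\times C$, we get a normal projective variety $X$ and a morphism $f\colon X\to C$ with generic fiber $V$. The closed set where $X$ is not Cohen--Macaulay lies over a finite subset of $C$. Let $E$ be a reduced divisor on $C$ that contains this subset and $0$. Apply Theorem~\ref{thm_proj} with $D=f^*E$, and let $X'_R$ be the base change of the resulting variety to $\Spec R$. Its generic fiber is $V$, and the pullback of $D$ to it is $D'=\dv(t)$.

Let $e$ be a common multiple of the multiplicities of $D'$, and let $\cV$ be the normalization of $X'_R\otimes_RR[t^{1/e}]$. It is flat and projective over $R[t^{1/e}]$. Its generic fiber is $V\otimes_KK(t^{1/e})$, since this scheme is \'etale over $V$ and hence normal. As in the proof of Lemma~\ref{lem_descent}, the push-forward of $\cO_{\cV}$ to $X'_R$ decomposes into eigensheaves as
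$$\bigoplus_{i=0}^{e-1}\cO_{X'_R}\big(\lfloor iD'/e\rfloor\big)\cdot t^{i/e}.$$
Each summand is Cohen--Macaulay by Theorem~\ref{thm_proj}. Hence $\cV$ is Cohen--Macaulay, and so is its special fiber, which is the Cartier divisor defined by $t^{1/e}$. Over a component of $D'$ of multiplicity $m$, the ramification index of $\cV\to X'_R$ is $e/m$. Thus $t^{1/e}$ vanishes to order one along every component of the special fiber. This fiber is generically reduced and Cohen--Macaulay, hence reduced.
\end{proof}

\begin{rmk}\label{rmk_field}
Theorems~\ref{thm_main} and \ref{thm_proj} hold over any field $k$ of characteristic zero. In the proof of Theorem~\ref{thm_proj} one takes $o$ to be a rational point, which is possible since $k$ is infinite. The only other change is in the construction of $\fa_\lambda$. One applies Proposition~\ref{prop_local} over $\overline k$ to each irreducible component of $Z_\lambda\otimes_k\overline k$, and multiplies the resulting ideals and their finitely many Galois conjugates. The product descends to an invariant admissible ideal over $k$. It has the required property, because the sheaves $\cN_c$ commute with the extension $k\subseteq\overline k$ and local freeness descends.
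\end{rmk}

\end{document}
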